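# Second adjointness for the Casselman–Jacquet functor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Gaitsgory and Yom Din conjectured that the derived Casselman–Jacquet functor of a symmetric pair is right adjoint to the principal series functor. We prove this over any algebraically closed field of characteristic zero and for every central character. We also extend it from minimal to arbitrary split parabolics, and from symmetric to arbitrary reductive spherical subgroups. The proof is algebraic. It combines the b-function lemma with a formal stationary phase expansion.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $0$, and let $G$ be a connected reductive group with flag variety $X$. We use the notation of [CGY]. A *$G$-category* is a cocomplete DG category with an action of $D(G)$, where $D(-)$ denotes D-modules. The functors $\mathrm{Av}_*$ and $\mathrm{Av}_!$ are the right and the partially defined left adjoint to forgetting equivariance. We omit forgetful functors from the notation.

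### Previous results

Let $K=G^\theta$ be a symmetric subgroup. Let $P^+=LN^+$ be a minimal $\theta$-split parabolic, $P^-=\theta P^+=LN^-$ and $M=K\cap L$. Let $\mathcal C$ be $\mathfrak g\text{-mod}_\chi$ or $D_\lambda(X)$.

The main theorem of [CGY], extending [CY], says that the Casselman–Jacquet functor $J:\mathcal C^K\to\mathcal C^{MN^-}$ is t-exact and that
$$J\simeq \mathrm{Av}^{N^-}_!\mathrm{Av}^{N^+}_*\simeq \mathrm{Av}^{N^-}_*\mathrm{Av}^{N^+}_!.\tag{1}$$
This expresses the adjoints of $J$ as composites of two averaging functors. The *second adjointness conjecture* [CGY, Conjectures 4.4.5 and 4.4.8] predicts that the left adjoint is just the principal series functor $\mathrm{Av}_*^{K/M}$, up to a determinant line and a shift.

The conjecture goes back to [Y1], and equivalent forms are given in [GY]. As explained in [GY], its counterpart for abelian categories over $\mathbb C$ is Casselman's canonical pairing, which is constructed analytically [Ca, HS]. That pairing yields second adjointness for tempered representations [Y2]. To my knowledge the conjecture itself has remained open.

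### New results

Let $H\subset G$ be a reductive spherical subgroup, possibly disconnected.

**Definition.** Opposite parabolics $P^\pm=LN^\pm$ are *$H$-split* if $H\cap P^+=H\cap P^-=:M$, and there are a character $\omega$ of $L$ and functions $f_\pm\in k[G]$ such that:

- $\langle\omega,\check\alpha\rangle>0$ for all roots $\alpha$ of $N^+$;
- $f_\pm(1)=1$, and $f_\pm(hgp)=f_\pm(g)\,\omega(p)^{\pm1}$ for $h\in H$, $p\in P^\pm$;
- $\{f_\pm\ne0\}=HP^\pm$;
- $1$ is a critical point of $f:=f_+|_{N^-}$.

Every $\theta$-split parabolic of a symmetric pair is of this kind. Every reductive spherical $H$ has such a pair for which $HP^+$ is the open $(H,B)$-double coset, $B$ being a Borel subgroup (Lemma 2.1).

Put $d=\dim N^\pm=\dim H/M$ and $\varepsilon=\det(\mathfrak h/\mathfrak m)$. This is a line on which $M$ acts by a sign character. For a $G$-category $\mathcal C$, put
$$\Upsilon=\mathrm{Av}^{N^+}_*:\mathcal C^{MN^-}\to\mathcal C^{MN^+},\qquad J=\mathrm{Av}_*^{N^-}(\mathrm{Av}_*^{N^+})^R\mathrm{Av}_*^{N^+}.$$
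This is the definition of $J$ in [CGY]. It says that $J$ is right adjoint to $\Upsilon$, viewed as a functor to $\mathcal C^M$.

In §3 we define *finite* objects of $\mathcal C^{MN^-}$. For $\mathfrak g$-modules, finiteness means that the center of $U(\mathfrak l)$ acts locally finitely on cohomology.

**Theorem A.** *Let $H$ be reductive and spherical, and let $P^\pm$ be $H$-split.*

*(a) Let $\mathcal C$ be any $G$-category and let $c\in\mathcal C^{MN^-}$ be finite. Then $\mathrm{Av}^{H/M}_!$ is defined on $\Upsilon c$, and there is a functorial isomorphism*
$$\mathrm{Av}^{H/M}_!\,\Upsilon c\;\simeq\;\mathrm{Av}^{H/M}_*(\varepsilon\otimes c)[d].$$

*(b) Let $\mathcal C$ be $\mathfrak g\text{-mod}_\chi$ or $D_\lambda(X)$, with $\chi$ or $\lambda$ arbitrary. Then every $c\in\mathcal C^{MN^-}$ is finite, and functorially in $c$ and $e\in\mathcal C^H$,*
$$\mathrm{Hom}_{\mathcal C^H}\big(\mathrm{Av}^{H/M}_*(\varepsilon\otimes c)[d],\,e\big)\simeq\mathrm{Hom}_{\mathcal C^{MN^-}}(c,\,Je).$$

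For general $k$ these isomorphisms depend on one choice, made independently of $\mathcal C$. For $k=\mathbb C$ we give a canonical choice, determined by $\omega$. For symmetric pairs one may always take $\omega=\det(\mathfrak n^+)^2$.

**Corollary B.** *In the setting of [CGY], let $\ell=\det\mathfrak k\otimes(\det\mathfrak m)^{-1}[d]$, with $K$ acting naturally on $\det\mathfrak k$. The second adjointness conjecture holds, and there are adjunctions between $\mathcal C^{MN^-}$ and $\mathcal C^K$*
$$\ell\otimes\mathrm{Av}_*^{K/M}\ \dashv\ J\ \dashv\ \ell^{-1}\otimes\mathrm{Av}_!^{K/M}.$$
*The conjectured functional equation [CGY, Conjecture 4.4.6] also holds: on $D_\lambda(X)^{MN^+}$,*
$$\text{Ps-Id}_{K\backslash X}\circ\mathrm{Av}_*^{K/M}[2\dim X-\dim M]\simeq\ell\otimes\mathrm{Av}_*^{K/M}\circ\Upsilon^{-1}.$$

Finiteness cannot be dropped from (a). Take $(G,H)=(SL_2,SO_2)$, $\mathcal C=D(G/MN^-)$, and $c$ the delta module at the base point. The right side is supported on a curve, while the left side has two-dimensional support.

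### Method

We show that the Radon transform from $G/N^+$ to $G/N^-$ turns $!$-extensions from $HP^+$ into $*$-extensions from $HP^-$. After twisting by $f_+^s$ with $s$ transcendental, the two kinds of extension agree, and the transform is computed by stationary phase at one point. We then specialize $s$ to a large integer. The twist becomes trivial, but $f_+^s$ specializes to a $!$-extension and $f_-^{-s}$ to a $*$-extension.

This use of b-functions is modelled on Gyoja's treatment of the Fourier transform on prehomogeneous vector spaces [Gy]. The Radon transforms are the intertwining functors of [BB2]. The integral we expand is a formal version of Harish-Chandra's $c$-function integral.

### Conventions

D-modules are left modules, and $q^\circ$ denotes $\mathcal O$-module pullback. We use two standard facts about actions of affine algebraic groups on categories ([Be, §2], [Ga, Appendix D]).

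- **(C1)** Invariants agree with coinvariants. Hence they commute with tensor products, and $G$-linear functors $D(G/Q)\to\mathcal C$ correspond to objects of $\mathcal C^Q$, by evaluation on the delta module.
- **(C2)** A continuous left or right adjoint of a $G$-linear functor is $G$-linear.

## 2. Split parabolics

For a character $\omega$ of $L$ that is positive on the coroots of $N^+$, let $\kappa_\omega\in k[G]$ be the highest weight matrix coefficient, so that $\kappa_\omega(n^-ln^+)=\omega(l)$. By the Bruhat decomposition, $\{\kappa_\omega\neq0\}=P^-P^+$.

**Lemma 2.1.** *(a) If $H$ is open in $G^\theta$ and $P^-=\theta P^+$ is opposite to $P^+$, then $P^\pm$ are $H$-split.*

*(b) If $H$ is reductive and $HB$ is open for a Borel subgroup $B$, there is an $H$-split pair with $HP^+=HB$.*

*Proof.* (a) Clearly $H\cap P^+=H\cap P^-$. Put
$$\omega_0=\det\mathfrak n^+,\quad\omega=\omega_0^2,\quad f_+(g)=\kappa_{\omega_0}(\theta(g)^{-1}g),\quad f_-=f_+\circ\theta.$$
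The transformation rules follow from $\omega_0\circ\theta=\omega_0^{-1}$. If $f_+(g)\neq0$, then $gP^+g^{-1}$ is opposite to its $\theta$-conjugate. Hence $\mathfrak h+\mathrm{Ad}_g\mathfrak p^+=\mathfrak g$, so $HgP^+$ is open and equals $HP^+$. Finally, $d\kappa_{\omega_0}(1)$ kills $\mathfrak n^\pm$, so $1$ is a critical point of $f$.

(b) The variety $H\backslash G$ is affine. Choose a $B$-eigenvector $f_+$ in the ideal of the complement of the open orbit, with $f_+(1)=1$. Let $P^+$ be the stabilizer of its line and $\omega$ its weight. Then $\{f_+\ne0\}=HB=HP^+$.

The covector $z=df_+(1)$ kills $\mathfrak h$, equals $d\omega$ on $\mathfrak p^+$, and is fixed by $H\cap P^+$. We claim that its stabilizer is a Levi subgroup $L$ of $P^+$ and that the corresponding pair is $H$-split. These assertions are invariant under extension of algebraically closed fields, so we may assume $k=\mathbb C$. We use a Kempf–Ness argument.

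Write $f_+(g)=\xi(gv)$, with $v$ a highest weight vector and $\xi$ an $H$-invariant functional. Choose a compact form $G_c$ meeting $H$ in a compact form of $H$, and a $G_c$-invariant Hermitian form with $\|v\|=1$. Let $g_0$ maximize $|f_+|$ on $G_c$. For $h\in H$, write $hg_0v=t\,g_1v$ with $g_1\in G_c$ and $t\in\mathbb C$. Then $|f_+(g_0)|=|t|\,|f_+(g_1)|$, so $|t|\geq1$. Thus $g_0v$ has minimal length in its $H$-orbit.

Since $g_0\in HP^+$, after conjugating $G_c$ by an element of $H$ we may assume that $v$ itself has minimal length. Then $x\mapsto(xv,v)/(v,v)$ kills $\mathfrak h$ and equals $d\omega$ on $\mathfrak p^+$, so it equals $z$.

Let $g\mapsto\bar g$ be the conjugation fixing $G_c$, and put $P^-=\overline{P^+}$. The covector $z$ kills $\mathfrak n^\pm$, so its stabilizer is $L=P^+\cap P^-$. Hence $H\cap P^+=H\cap L$. This group is stable under conjugation, so it also equals $H\cap P^-$. Take $f_-(g)=\overline{f_+(\bar g)}$. ∎

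From now on fix an $H$-split pair. The variety $H/M=\{f_+\ne0\}\subset G/P^+$ is affine, so $M$ is reductive. A spherical subgroup has finitely many orbits on $X$ [Br]. Hence $M$ has finitely many orbits on the flag variety of $L$.

As $M$-modules, $\mathfrak n^-\simeq\mathfrak h/\mathfrak m\simeq\mathfrak n^+$, and $\mathfrak n^+\simeq(\mathfrak n^-)^*$ by the Killing form. Thus $M$ acts on $\varepsilon$ by signs. We identify $\varepsilon$ with the line $\det(\mathfrak n^-)^*$ of invariant volume forms $dn$ on $N^-$.

**Lemma 2.2.** *The critical point $1$ of $f$ is nondegenerate.*

*Proof.* Let $z=df_+(1)$ and $x,y\in\mathfrak n^-$. Write $x=x_{\mathfrak h}+x_{\mathfrak l}+x_+$ using $\mathfrak g=\mathfrak h+\mathfrak l+\mathfrak n^+$. By the transformation rules of $f_+$ and $z(\mathfrak n^-)=0$, the Hessian at $(x,y)$ equals $z([x_+,y])$. The pairing $z([\cdot,\cdot])$ between $\mathfrak n^+$ and $\mathfrak n^-$ is perfect, since $\langle\omega,\check\alpha\rangle\neq0$.

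So if $x$ is in the kernel of the Hessian, then $x_+=0$. Then $x_{\mathfrak h}\in\mathfrak h\cap\mathfrak p^-\subset\mathfrak l$, and hence $x=0$. ∎

## 3. Finite objects

Fix a Borel subgroup $B_L=TU_L$ of $L$. Let $Z$ be the center of $U(\mathfrak l)$, and let $\mathcal A$ be the abelian category of $(\mathfrak l,M)$-modules of finite length.

Since $M\subset L$ is reductive and spherical, $k[\mathfrak m^\perp]^{M^\circ}$ is a polynomial ring, it is finite over the image of $k[\mathfrak l^*]^L$, and $k[\mathfrak m^\perp]$ is free over it. See [Kn, §7] and [Pa], or [KR] for symmetric pairs.

Choose $z_1,\dots,z_r\in Z$ whose symbols restrict to a homogeneous system of parameters of this ring, and put $Z_0=k[z_1,\dots,z_r]$. For a finite-dimensional $M$-module $\tau$, let $U_\tau=U(\mathfrak l)\otimes_{U(\mathfrak m)}\tau$. Passing to associated graded modules shows that $U_\tau$ is free over $Z_0$ and that its $M$-isotypic components are finite over $Z_0$. In particular, objects of $\mathcal A$ have finite-dimensional isotypic components and Hom spaces.

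By localization [BB1] and finiteness of orbits, finitely generated $Z$-finite $(\mathfrak l,M)$-modules lie in $\mathcal A$. Moreover, there are finitely many simple modules with a given infinitesimal character.

The category $\mathcal A$ is a direct sum over classes of infinitesimal characters modulo $X^*(T)$. In each class fix one regular infinitesimal character, and call the simple modules having it *basic*. Every simple module is obtained from a basic one by a translation functor. Therefore:

> **(D)** Every object of $\mathcal A$ is obtained from basic modules by tensoring with finite-dimensional $L$-modules, taking direct summands, and taking extensions.

Let $D(L)_f\subset D(L)$ consist of the complexes for which $Z$ acts locally finitely on the cohomology of global sections. Tensoring with a finite-dimensional module preserves local $Z$-finiteness, by Kostant's theorem. So $D(L)_f$ contains the compact objects $\mathcal D_L\otimes_Zk_\nu$, where $\nu$ runs over the characters of $Z$, and they generate it. The inclusion has a continuous right adjoint, given on global sections by the local cohomology $\bigoplus_\nu R\Gamma_\nu$ over $Z$.

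On global sections, convolution is the derived tensor product over $U(\mathfrak l)$. Hence $D(L)_f$ is a two-sided ideal. For an $L$-category $\mathcal E$, put
$$\mathcal E_f=D(L)_f\otimes_{D(L)}\mathcal E,$$
and similarly for right actions. By (C2), this is a full $L$-stable subcategory of $\mathcal E$ with a continuous $L$-linear right adjoint $\mathrm{pr}$. It is preserved by $L$-linear functors.

We call $c\in\mathcal C^{MN^\pm}$ *finite* if it lies in $((\mathcal C^{N^\pm})_f)^M$.

Let $L$ act on $D(M\backslash L)$ on the right. The weakly $L$-equivariant objects are the complexes of $(\mathfrak l,M)$-modules. Forgetting weak equivariance sends $\sigma$ to $E_\sigma=\mathcal O_L\otimes\sigma$. The right adjoint of this functor is $\Gamma=\Gamma(L,-)$.

Let $\delta\in D(M\backslash L)^M$ be the delta module at the base point, and put $u=\mathrm{pr}(\delta)$.

**Lemma 3.1.** *The objects $E_\sigma$, for $\sigma\in\mathcal A$, generate $D(M\backslash L)_f$. The object $u$ is concentrated in one cohomological degree.*

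*Proof.* The complexes $U_\tau\otimes^{\mathbb L}_Zk_\nu$ are bounded, with cohomology in $\mathcal A$. So if $F$ is right orthogonal to all $E_\sigma$, then $\mathrm{RHom}_Z(k_\nu,\mathrm{Hom}_M(\tau,\Gamma F))=0$ for all $\tau$ and $\nu$. For finite $F$ this forces $F=0$.

Up to a shift, $\Gamma\delta$ is a direct sum of modules $U_\tau$. On each of them $Z$ acts through a finite $Z_0$-algebra. Hence $\bigoplus_\nu R\Gamma_\nu(U_\tau)$ can be computed over $Z_0$. By freeness it is concentrated in degree $r$. ∎

## 4. The Radon transform in a family

Let $Y^\pm=G/N^\pm$, with projections $q^\pm:G\to Y^\pm$. The Radon transform
$$R=q^-_*\,(q^+)^\circ:D(Y^+)\to D(Y^-)$$
is $G\times L$-linear. It is right t-exact, because $q^-$ is affine.

Let $j$ denote either open embedding $HP^\pm/N^\pm=H\times^ML\hookrightarrow Y^\pm$. We identify $H$-equivariant D-modules on these open sets with $D(M\backslash L)$, by $\mathcal O$-module restriction to $L$. A *$!$-extension* is a complex that is left orthogonal to all complexes supported off the open set.

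We recall the b-function lemma. Let $g$ be a function on a smooth variety, $j$ the inclusion of $\{g\ne0\}$, and $E$ a coherent D-module on that open set. A *lattice* for $g^sE$ is a coherent $\mathcal D[s]$-submodule $\mathcal M\subset j_*(g^sE[s])$ whose restriction to the open set is $g^sE[s]$. Write $\mathcal M_n=\mathcal M/(s-n)$, and identify $g^s$ with $g^n$ there.

**Lemma 4.1** ([BG, Theorem 1 and §3]). *Let $E$ be holonomic. Over $k(s)$, every lattice equals $j_!(g^sE)=j_{!*}(g^sE)=j_*(g^sE)$. For integers $n\gg0$, we have $\mathcal M_n=j_!E$ and $\mathcal M_{-n}=j_*E$.*

We also use the following spreading principle. It holds because coherent modules are locally finitely presented.

> **(S)** A coherent $\mathcal D[s]$-module that vanishes over $k(s)$ is killed by a nonzero polynomial $\beta(s)$. An isomorphism over $k(s)$ between coherent $\mathcal D[s]$-modules extends to an isomorphism over some $k[s,\beta^{-1}]$.

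Weakly $L$-equivariant D-modules on $Y^\pm$ are modules over a sheaf of algebras on $G/P^\pm$ that is locally $\mathcal D\otimes U(\mathfrak l)$. Fix a regular character $\nu$ of $Z$, and let $\nu_s$ be its twist by $s\omega$. A *$\nu_s$-module* is a module over the central reduction of this sheaf at $\nu_s$.

Apply localization [BB1] along the fibers of $X^\pm=G/B_LN^\pm\to G/P^\pm$. It identifies $\nu_s$-modules with twisted D-modules on $X^\pm$. The twist is $\mu=\mu_0+s\omega$, where $\mu_0$ is $L$-dominant and corresponds to $\nu$. We regard these as D-modules on $G/U_LN^\pm$ that are homogeneous of degree $\mu$ for $T$.

This equivalence is t-exact and preserves coherence. It commutes with $j^*$ and $j_*$, and turns $R$ into the pull-push through $G/U_L$.

**Proposition 4.2.** *(a) Over any algebraically closed field containing $k(s)$, the functor $R$ is a t-exact equivalence between the derived categories of $\nu_s$-modules on $Y^+$ and on $Y^-$.*

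*(b) Let $\mathcal M$ be a coherent $\nu_s$-module on $Y^+$ over $k[s]$. There are a bounded complex $\mathcal R\mathcal M$ of $\nu_s$-modules with coherent cohomology and a map $\mathcal R\mathcal M\to R\mathcal M$. This map is an isomorphism over $k(s)$, and on derived fibers at $s=n\gg0$. The construction is functorial and compatible with translations by $G$.*

*Proof.* We work on $X^\pm$.

(a) Let $R'$ be the transform in the opposite direction. The kernel of $R'R$ is a $G$-equivariant complex on $X^+\times X^+$ with twist $(-\mu,\mu)$. Its fiber at the $T$-fixed point $(1,w)$ vanishes unless $w\mu-\mu$ is integral. Since $s$ is transcendental, integrality forces $w\omega=\omega$, that is, $w\in W_L$. So $R'R\delta_1$ is supported on $L/B_L\subset X^+$.

On the open set $N^+\times L/B_L\subset X^-$ we have $R\delta_1=\mathcal O\boxtimes\delta_1$. By base change and contractibility of $N^+$, the $!$-restriction of $R'R\delta_1$ to $L/B_L$ is $\delta_1$. Thus $R'R\delta_1=\delta_1$, and by equivariance the kernel is that of the identity.

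Likewise $RR'\simeq\mathrm{Id}$. Mutually inverse right t-exact functors are t-exact.

(b) Let $\iota:\Omega\hookrightarrow G/U_LN^+\times G/U_LN^-$ be the locus where $g_2^{-1}g_1\in N^-B_LN^+$. Let $b:\Omega\to T$ be the $T$-component of $g_2^{-1}g_1$. Then $\Omega\simeq G/U_L\times T$, and the projection formula gives
$$R\mathcal M=p_{2*}\big(p_1^\circ\mathcal M\otimes^{\mathbb L}_{\mathcal O[s]}\iota_*b^{-\mu}\big).$$
Here $p_1,p_2$ are the projections from $X^+\times X^-$, and the tensor product is untwisted along $X^+$.

The function $\kappa=\kappa_\omega(g_2^{-1}g_1)$ restricts to $\omega\circ b$ on $\Omega$, and $\Omega$ is closed in $\{\kappa\neq0\}$. So $\iota_*b^{-\mu}$ is the $*$-extension from $\{\kappa\ne0\}$ of $\kappa^{-s}$ times a holonomic module.

Choose a lattice $\mathcal K\subset\iota_*b^{-\mu}$ generated by a $G$-stable $\mathcal O$-coherent subsheaf $\mathcal K_0$. Define $\mathcal R$ by the displayed formula, with $\mathcal K$ in place of $\iota_*b^{-\mu}$. By Lemma 4.1, the map $\mathcal R\mathcal M\to R\mathcal M$ is an isomorphism over $k(s)$ and at $s=n\gg0$.

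It remains to prove coherence. Let $\mathcal D'$ be the sheaf of twisted differential operators on $X^+\times X^-$, with parameter $s$, that differentiate only along $X^-$. The subsheaf $\mathcal D'\mathcal K_0$ is stable under the diagonal action of $\mathfrak g$ and under $\mathfrak g$ acting on $X^-$. Hence it is stable under $\mathfrak g$ acting on $X^+$. Since $X^+$ is homogeneous, $\mathcal D'\mathcal K_0=\mathcal K$. Thus $\mathcal K$ is $\mathcal D'$-coherent.

If $\mathcal M$ is free of rank one over an open subset of $X^+$, then $p_1^\circ\mathcal M\otimes\mathcal K$ is induced there from the $\mathcal D'$-module $\mathcal K$, so it is coherent. Local free resolutions then show that the derived tensor product has coherent cohomology for every coherent $\mathcal M$. It is bounded because $\mathcal O[s]$ is regular. Finally, $p_2$ is proper, so $p_{2*}$ preserves coherence. ∎

## 5. Stationary phase

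### A formal integral

Put $\hbar=1/s$. By Lemma 2.2 and the formal Morse lemma, there are formal coordinates at $1\in N^-$ in which $\log f=-\frac12\sum x_i^2$. For $\psi\in k[[x]]$, put
$$\langle\psi\rangle=\Big(\exp\big(\tfrac\hbar2\textstyle\sum\partial_i^2\big)\psi\Big)(0)\in k[[\hbar]].$$
Then $\langle x_i\psi\rangle=\hbar\langle\partial_i\psi\rangle$. Write $dn=\varrho\,dx$ and set $\int\varphi=\langle\varphi\varrho\rangle/\langle\varrho\rangle$.

The identity above says that $f^s\varphi\,dn\mapsto\int\varphi$ kills exact forms. Together with $\int1=1$, it determines the functional modulo each power of $\hbar$, by induction. So $\int$ is independent of the coordinates and is $M$-invariant. Each of its coefficients depends on a finite jet, and
$$\int\varphi=\varphi(1)+O(\hbar),\qquad\int f\varphi=\int\varphi-\tfrac d2\,\hbar\,\varphi(1)+O(\hbar^2).\tag{2}$$

Let $F$ be a weakly $L$-equivariant D-module on $Y^+$. Its $L$-invariant sections over the open cell $N^-\times L$ form a $\mathcal D(N^-)\otimes U(\mathfrak l)$-module. Let $\mathrm{DR}(F)$ be the de Rham complex of this module along $N^-$, placed in degrees $0,\dots,d$. The preimage in $G$ of $L\subset Y^-$ is $N^-\times L$. So base change gives
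$$RF|_L=E_{\mathrm{DR}(F)[d]}.\tag{3}$$
On the cell we have $f_+^s=f^s\omega^s$. For modules involving $f_+^s$, we drop the factor $\omega^s$ when forming $\mathrm{DR}$. Then (3) holds after multiplying its right side by $\omega^s=f_-^{-s}|_L$.

For $\sigma\in\mathcal A$, define an $(\mathfrak l,M)$-module over $k(s)$ by
$$\Psi(\sigma)=\varepsilon^{-1}\otimes H^d\,\mathrm{DR}\big(j_*(f_+^sE_\sigma)_{k(s)}\big).$$
It is spanned by the classes $[\varphi]=dn^{-1}\otimes[f^s\varphi\,dn]$. Here $\varphi$ is a section of a D-module on $\{f\ne0\}\subset N^-$ with a commuting $\mathfrak l$-action, whose fiber at $1$ is $\sigma$.

The connection identifies the completion of this module at $1$ with $\sigma[[x]]$, compatibly with $\mathfrak l$ and $M$. Applying $\int$ to Taylor series gives a map of $(\mathfrak l,M)$-modules
$$I_\sigma:\Psi(\sigma)\otimes_{k(s)}k((\hbar))\to\sigma\otimes k((\hbar)).$$
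No completion of the target is needed, because the source is locally $M$-finite and $\sigma$ has finite-dimensional isotypic components. The map $I_\sigma$ is natural in $\sigma$ and commutes with tensoring by finite-dimensional $L$-modules.

### Specialization

**Proposition 5.1.** *Let $\sigma\in\mathcal A$, and let $\mathcal M$ be a lattice for $f_+^sE_\sigma$ on $Y^+$.*

*(a) The module $j_*(f_+^sE_\sigma)_{k(s)}$ is a $!$-extension, and so is $\mathcal M_n$ for $n\gg0$. In particular, $j_!E_\sigma$ exists and equals $\mathcal M_n$.*

*(b) Put $\Phi(\sigma)=\varepsilon^{-1}\otimes H^d\mathrm{DR}(j_!E_\sigma)$. Then $\Phi(\sigma)\in\mathcal A$ and $Rj_!E_\sigma=j_*E_{\varepsilon\otimes\Phi(\sigma)}$. If $\sigma$ is basic, then $\Phi(\sigma)\simeq\sigma$.*

*(c) The complex defining $\Psi(\sigma)$ has cohomology only in degree $d$, and $I_\sigma$ is an isomorphism.*

*(d) A $k(s)$-basis of an $M$-isotypic component of $\Psi(\sigma)$ specializes, for $n\gg0$, to a basis of the same component of $\Phi(\sigma)$.*

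We first explain the specialization in (d). By the first assertion of (a), every lattice spans $j_*(f_+^sE_\sigma)$ over $k(s)$. By (S), any two lattices agree after inverting a polynomial. We may therefore use any one lattice, and we choose it stable under $H\times L$.

The $k[s]$-module
$$\mathcal H_\sigma=\varepsilon^{-1}\otimes H^d\mathrm{DR}(\mathcal M)$$
has generic fiber $\Psi(\sigma)$, and fiber $\Phi(\sigma)$ at every $n\gg0$. So each $\xi\in\Psi(\sigma)$ has specializations $\xi_n\in\Phi(\sigma)$, well defined for $n\gg0$. Specialization commutes with $\mathfrak l$, with $M$, with morphisms in $\mathcal A$, and with tensoring by finite-dimensional $L$-modules.

*Proof.* First let $\sigma$ be basic, with infinitesimal character $\nu$. On $X^\pm$, the module $E_\sigma$ corresponds to a simple $H$-equivariant twisted D-module on the open set. It is holonomic by finiteness of orbits.

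Lemma 4.1 now gives (a) in the category of $\nu_s$-modules. The forgetful functor from this category to D-modules on $Y^+$ has a right adjoint that commutes with restriction to open subsets of $G/P^+$. So the forgetful functor preserves $!$-extensions, and (a) follows.

Let $\mathcal M^-$ be an $H\times L$-stable lattice for $f_-^{-s}E_{\varepsilon\otimes\sigma}$ on $Y^-$. Both $\mathcal M$ and $\mathcal M^-$ are $\nu_s$-modules.

Extend scalars to an algebraic closure of $k((\hbar))$. By Lemma 4.1, both modules become simple $H$-equivariant modules. By Proposition 4.2(a), so does $R\mathcal M$. Its restriction to the open set is therefore simple or zero. By (3), the de Rham complex has cohomology only in degree $d$, and $\Psi(\sigma)$ is absolutely simple or zero. But $I_\sigma\ne0$ by (2). Hence $I_\sigma$ is an isomorphism, which proves (c).

Hom spaces from $\sigma$ commute with field extension, so $\Psi(\sigma)\simeq\sigma\otimes k(s)$. Over $k(s)$ we obtain a nonzero map
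$$R\mathcal M\to j_*j^*R\mathcal M\simeq\mathcal M^-$$
between absolutely simple equivariant modules. It is an isomorphism. By Proposition 4.2(b) and (S), it extends to
$$\mathcal R\mathcal M[\beta^{-1}]\simeq\mathcal M^-[\beta^{-1}]\tag{4}$$
for some nonzero polynomial $\beta$. This isomorphism is $H$-equivariant on cohomology, since it is so over $k(s)$ and $\mathcal M^-$ is torsion-free.

Specialize (4) at $s=n\gg0$. The left side becomes $Rj_!E_\sigma$. The right side becomes $j_*E_{\varepsilon\otimes\sigma}$, by Lemma 4.1. This proves (b).

Next restrict (4) and the map $\mathcal R\mathcal M\to R\mathcal M$ to $L$. We get an $M$-equivariant map $\sigma[s,\beta^{-1}]\to\mathcal H_\sigma[\beta^{-1}]$ that is bijective over $k(s)$ and at every $n\gg0$. This proves (d).

For general $\sigma$ we use (D). All four assertions pass to direct summands. They also pass to tensor products with a finite-dimensional $L$-module $F$. Indeed, on underlying D-modules this operation is tensoring with the vector space $F$, and each isotypic component of $F\otimes\sigma$ involves only finitely many components of $\sigma$.

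For an extension, intersect a lattice with the submodule and project it to the quotient. This gives an exact sequence of lattices, which stays exact at $s=n$ by flatness. Then (a) follows, and (b) and (c) follow from the long exact sequences. The resulting sequences for $\Psi$ and $\Phi$ are short exact, so (d) follows by choosing a compatible basis. ∎

Thus $\Phi$ is an exact endofunctor of $\mathcal A$ that commutes with tensoring by finite-dimensional $L$-modules.

**Proposition 5.2.** *There is an isomorphism of functors $\eta:\mathrm{Id}_{\mathcal A}\to\Phi$ compatible with tensoring by finite-dimensional $L$-modules. For $k=\mathbb C$ there is a canonical one, given by*
$$\eta(\varphi(1))=\lim_{n\to\infty}n^{d/2}[\varphi]_n.\tag{5}$$

*Proof.* **General $k$.** We may work in one class of infinitesimal characters. Naturality and tensor compatibility form a system of homogeneous linear equations on
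$$(\eta_\sigma)\in\prod_\sigma\mathrm{Hom}(\sigma,\Phi(\sigma)),$$
where $\sigma$ runs over a skeleton. Each equation involves finitely many factors. By (D), a solution that is invertible on the finitely many basic modules is invertible everywhere.

Consider a finite subsystem, and the same equations with $\Psi$ in place of $\Phi$. These are linear equations over $k(s)$ in finitely many unknowns. Over $k((\hbar))$ they have the invertible solution $(I_\sigma^{-1})$. Invertibility is an open condition and $k(s)$ is infinite. So they have a solution over $k(s)$ that is invertible on the basic modules.

The modules $\sigma$ are finitely presented. Hence this solution is given by maps $\sigma\to\mathcal H_\sigma[\beta^{-1}]$ satisfying the same equations, for a suitable $\beta$. Specializing at $n\gg0$ solves the subsystem for $\Phi$. For basic $\sigma$ the specialized map is nonzero by Proposition 5.1(d). It is then invertible, since $\Phi(\sigma)\simeq\sigma$ is simple.

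Now project the solution spaces of the finite subsystems to the product of the basic factors. This product is finite-dimensional, so the images stabilize, and the stable image contains an invertible tuple. A product of finite-dimensional vector spaces is linearly compact. Therefore this tuple lifts to a solution of the whole system.

**The canonical choice over $\mathbb C$.** Fix an $M$-type. Choose sections $\varphi_1,\dots,\varphi_m$ of that type whose values at $1$ form a basis of the isotypic component of $\sigma$. By (2) and Proposition 5.1(c), the row $v=([\varphi_i])$ is a basis of the corresponding component of $\Psi(\sigma)$. Moreover
$$([f\varphi_i])=v\,A(s),\qquad A(s)=1-\frac d{2s}+O(s^{-2}),$$
where $A$ is a matrix of rational functions.

The shift $s\mapsto s+1$ takes lattices to lattices, so $[f\varphi]_n=[\varphi]_{n+1}$ for $n\gg0$. Hence
$$(n+1)^{d/2}v_{n+1}=n^{d/2}v_n\,\big(1+O(n^{-2})\big).$$
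By Proposition 5.1(d), $v_n$ is a basis for $n\gg0$. So $n^{d/2}v_n$ converges to a basis of the component of $\Phi(\sigma)$. This defines a linear bijection $\eta:\sigma\to\Phi(\sigma)$.

Suppose $\xi\in\Psi(\sigma)$ satisfies $I_\sigma(\xi)=w+O(\hbar)$. Its coordinates in these bases are regular at $s=\infty$, and therefore $n^{d/2}\xi_n\to\eta(w)$. This proves (5) and independence of the choices. Both $I$ and specialization commute with $\mathfrak l$, with $M$, with morphisms and with tensoring. So $\eta$ does too. ∎

## 6. The identity of functors

**Theorem 6.1.** *The restriction functor $j^*:D(H\backslash Y^+)_f\to D(M\backslash L)_f$ has an $L$-linear left adjoint $j_!$. There is an isomorphism of $L$-linear functors*
$$R\circ j_!\simeq j_*\circ(\varepsilon\otimes-):\ D(M\backslash L)_f\to D(H\backslash Y^-)_f.$$

*Proof.* For $\sigma\in\mathcal A$, the module $j_!E_\sigma$ of Proposition 5.1 is $H$-equivariant. It is finite, by the basic case and (D). Its orthogonality to complexes supported off the open set also holds equivariantly, by the bar resolution. So the left adjoint exists on the generators of Lemma 3.1, hence everywhere. It is $L$-linear by (C2).

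Put $\Phi=\varepsilon^{-1}\otimes j^*Rj_!$. This is an $L$-linear endofunctor of $D(M\backslash L)_f$. The functor it induces on weakly equivariant objects extends the functor $\Phi$ of §5. The natural map
$$Rj_!\to j_*(\varepsilon\otimes\Phi)$$
is an isomorphism on generators by Proposition 5.1(b), so it is an isomorphism. It remains to construct an $L$-linear isomorphism $\mathrm{Id}\simeq\Phi$.

By (C1), the $L$-linear functors $\mathrm{pr}$ and $\Phi\circ\mathrm{pr}$ on $D(M\backslash L)$ correspond to the objects $u$ and $\Phi(u)$ of $D(M\backslash L/M)$. Since $\mathrm{pr}$ is the identity on finite objects, it suffices to show that $u\simeq\Phi(u)$. By Lemma 3.1, we may replace $u$ by a shift $u_0$ that is an $M\times M$-equivariant D-module on $L$.

The $(\mathfrak l,M)$-module $W=\Gamma(u_0)$ is locally $Z$-finite, so it is a filtered union of objects of $\mathcal A$. An $L$-linear functor commutes with $\Gamma$, which is weak averaging. Hence $\Gamma(\Phi u_0)=\Phi(W)$. In particular, $\Phi u_0$ is concentrated in degree zero.

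Proposition 5.2 gives an isomorphism of $(\mathfrak l,M)$-modules
$$\eta_W:\Gamma(u_0)\to\Gamma(\Phi u_0),$$
where $(\mathfrak l,M)$ acts by left translations. We check that it respects the remaining structure.

- The multiplication $k[L]\otimes W\to W$ is a map of $(\mathfrak l,M)$-modules. It is obtained by applying $\Gamma$ to the counit $E_W\to u_0$. By $L$-linearity, $\Phi$ takes it to the multiplication on $\Gamma(\Phi u_0)$. Since $\eta$ is natural and compatible with tensoring by the $L$-module $k[L]$, the map $\eta_W$ is $k[L]$-linear.
- Right translations by elements of $M$ are automorphisms of the $(\mathfrak l,M)$-module $W$. So $\eta_W$ commutes with them, by naturality.

The algebra $\mathcal D(L)$ is generated by $k[L]$ and $\mathfrak l$. Thus $\eta_W$ is an isomorphism of $M\times M$-equivariant D-modules. ∎

## 7. Proofs of the main results

**Proof of Theorem A(a).** Put $\mathcal E^\pm=(\mathcal C^{N^\pm})_f$. The functor $\Upsilon$ is $L$-linear, so it maps $\mathcal E^-$ to $\mathcal E^+$. Consider the $G$-linear action functors
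$$\pi^\pm:\ D(Y^\pm)_f\otimes_{D(L)}\mathcal E^\pm=D(G)\otimes_{D(P^\pm)}\mathcal E^\pm\longrightarrow\mathcal C.$$
Each factors as
$$D(G)\otimes_{D(P^\pm)}\mathcal E^\pm\to D(G)\otimes_{D(P^\pm)}\mathcal C\simeq D(G/P^\pm)\otimes\mathcal C\to\mathcal C.$$
The first arrow has a continuous right adjoint, because the inclusion $\mathcal E^\pm\to\mathcal C$ has one. So does the last, because $G/P^\pm$ is proper. By (C2), the right adjoint of $\pi^\pm$ commutes with forgetting equivariance. Therefore $\pi^\pm$ commutes with $\mathrm{Av}_!$ wherever $\mathrm{Av}_!$ is defined on its source. Being $G$-linear, it also commutes with $\mathrm{Av}_*$.

Let $i^\pm:L\to Y^\pm$ be the closed embeddings of the base fibers. For
$$c\in(\mathcal E^\pm)^M=D(M\backslash L)_f\otimes_{D(L)}\mathcal E^\pm$$
we have $c=\pi^\pm(i^\pm_*\otimes\mathrm{id})(c)$.

On $H$-equivariant objects, $(i^\pm)^!=j^*[-d]$ and $(i^\pm)^*=j^*[d]$. Passing to adjoints gives
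$$\mathrm{Av}^{H/M}_!\,i^+_*=j_![d],\qquad\mathrm{Av}^{H/M}_*\,i^-_*=j_*[-d].$$
The adjunctions $(i^+_*,(i^+)^!)$ and $(j_!,j^*)$ are $L$-linear, so they persist after tensoring with $\mathcal E^+$. For $c\in(\mathcal E^-)^M$ we obtain
$$\mathrm{Av}_!^{H/M}\Upsilon c=\pi^+(j_!\otimes\Upsilon)(c)[d],\qquad\mathrm{Av}_*^{H/M}c=\pi^-(j_*\otimes\mathrm{id})(c)[-d].\tag{6}$$
In particular, the first of these objects is defined.

Next we claim that
$$\pi^+\circ(\mathrm{id}\otimes\Upsilon)\simeq\pi^-\circ(R[-d]\otimes\mathrm{id})\tag{7}$$
as $G$-linear functors $D(Y^+)\otimes_{D(L)}\mathcal E^-\to\mathcal C$. The source is induced from the $P^+$-category $\mathcal E^-$, on which $P^+$ acts through $L$. So it suffices to compare the $P^+$-linear restrictions along $i^+_*$. Base change gives
$$R\,i^+_*[-d]=q^-_*(q^+)^*i^+_*=\mathrm{Av}_*^{N^+}i^-_*.$$
Hence both restrictions are $\mathrm{Av}^{N^+}_*:\mathcal E^-\to\mathcal C$, which proves (7).

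Combining (6), (7) and Theorem 6.1, we get
$$\mathrm{Av}_!^{H/M}\Upsilon c\simeq\pi^-(Rj_!\otimes\mathrm{id})(c)\simeq\pi^-(j_*\otimes\mathrm{id})(\varepsilon\otimes c)\simeq\mathrm{Av}_*^{H/M}(\varepsilon\otimes c)[d].$$
The only choice made is that of $\eta$ in Proposition 5.2. ∎

**Proof of Theorem A(b).** Let $\mathcal C=\mathfrak g\text{-mod}_\chi$. The restriction functor $\mathcal C^{N^-}\to\mathfrak l\text{-mod}$ is $L$-linear and conservative. So it suffices to show that $Z$ acts locally finitely on any module $V$ with central character $\chi$ on which $\mathfrak n^-$ acts locally nilpotently.

Let $V_m$ be the subspace killed by $(\mathfrak n^-)^m$. The Harish-Chandra homomorphism makes $Z$ finite over the center of $U(\mathfrak g)$, so $V_1$ is locally $Z$-finite. The quotient $V_{m+1}/V_m$ embeds in $\mathrm{Hom}((\mathfrak n^-)^{\otimes m},V_1)$, so it is locally $Z$-finite too. Hence so is $V=\bigcup V_m$.

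The $G$-category $D_\lambda(X)$ is equivalent to some $\mathfrak g\text{-mod}_\chi$: twist by an equivariant line bundle to make $\lambda$ regular, and apply localization [BB1, BB2]. So all objects are finite in this case as well.

By the definition of $J$,
$$\mathrm{Hom}_{\mathcal C^{MN^-}}(c,Je)=\mathrm{Hom}_{\mathcal C^M}(\Upsilon c,e)=\mathrm{Hom}_{\mathcal C^H}(\mathrm{Av}_!^{H/M}\Upsilon c,e).$$
Now apply (a). ∎

**Proof of Corollary B.** For a minimal $\theta$-split parabolic, $M$ contains $[L,L]$, so $M$ acts trivially on $\det\mathfrak m$. Hence $\varepsilon[d]=\ell|_M$, and Theorem A gives
$$\mathrm{Av}_!^{K/M}\circ\Upsilon\simeq\ell\otimes\mathrm{Av}_*^{K/M}.\tag{8}$$
This is [CGY, Conjecture 4.4.5]. The first adjunction is Theorem A(b).

Let $\Upsilon^-=\mathrm{Av}_*^{N^-}:\mathcal C^{MN^+}\to\mathcal C^{MN^-}$. Both $\Upsilon$ and $\Upsilon^-$ are equivalences [CGY, §4.1]. By (1), the right adjoint of $J$ is $\mathrm{Av}_*^{K/M}\circ(\Upsilon^-)^{-1}$. By (8) with $P^+$ and $P^-$ interchanged, this is $\ell^{-1}\otimes\mathrm{Av}_!^{K/M}$.

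Finally, [CGY, Corollary 4.4.2] identifies the left side of the functional equation with $\mathrm{Av}_!^{K/M}$. So that equation also follows from (8). ∎
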